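\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem,algorithm,algorithmic,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}

\title{Feasibility Correction and the Density of Spherical Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every covering of the $d$-dimensional sphere by equal caps smaller than a hemisphere has density at least $d/e^2$. This establishes the conjectured linear lower bound for all radii. The order $d$ is best possible. The proof treats a random point of the sphere as an almost feasible solution of a system of linear inequalities and corrects it while controlling its norm. Our correction theorem needs no restricted isometry property and no other assumption on the directions of the constraints. It also shows that caps of small measure and density $\delta\le c(\varepsilon)d$ leave at least a fraction $(1-\varepsilon)e^{-(1+\varepsilon)\delta}$ of the sphere uncovered. The exponent is sharp.
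\end{abstract}

\section{Introduction}

Let $\Sph^d\subset\R^{d+1}$ be the unit sphere, $d\ge2$, with its uniform probability measure $\sigma$. Fix a radius $\varphi\in(0,\pi/2)$ and centers $a_1,\ldots,a_n\in\Sph^d$, and form the caps
\begin{equation}\label{eq:caps}
    C_i=\{x\in\Sph^d:a_i^\top x\ge\cos\varphi\},\qquad i=1,\ldots,n.
\end{equation}
If $p$ is their common measure, the \emph{density} of the family is $\delta=np$. A family that covers the sphere has $\delta\ge1$. The conjectured simplex bound \cite[Conjecture~6.7.3]{Bor}, which goes back to Coxeter, Few, and Rogers \cite{CFR}, predicts far more overlap. Even the predicted order of magnitude has remained open; see \cite{BW,JM}.

\begin{problem}[Covering density]\label{problem:density}
Is there an absolute constant $c>0$ such that every covering of $\Sph^d$ by equal caps of radius less than $\pi/2$ has density at least $cd$?
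\end{problem}

We approach Problem~\ref{problem:density} through linear inequalities. Given thresholds $b_1,\ldots,b_n>0$, let
\begin{equation}\label{eq:K}
    K=\{x\in\R^{d+1}:a_i^\top x\le b_i\text{ for all }i\}.
\end{equation}
If all $b_i=\cos\varphi$, the caps fail to cover the sphere exactly when $K$ contains a point of norm greater than one. A uniformly random point $\theta\in\Sph^d$ violates $\delta$ of these constraints on average. It is therefore an almost feasible point, and we may try to repair it.

\begin{problem}[Correction with the norm as objective]\label{problem:correction}
Suppose that $\theta$ violates, on average, far fewer than $d$ constraints in \eqref{eq:K}. Move it a short distance into $K$ while losing very little of its norm.
\end{problem}

For a linear objective, Abdalla, Vershynin, and Zou \cite{AVZ} solved such a problem under a restricted isometry property (RIP) of the constraint matrix. That hypothesis is unavailable here, because the centers are arbitrary and their number is not bounded in terms of $d$. We use the randomness of the starting point in its place. Write $S(t)=\Prob\{\theta_1>t\}$, so that $p=S(\cos\varphi)$.

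\begin{definition}[Violation energy]
The violation energy of the system \eqref{eq:K} is
\begin{equation}\label{eq:energy}
    \cE=\frac ed\int_0^1\rho^{-1/d}\sum_{i=1}^nS\bigl(b_i/\sqrt\rho\bigr)\,d\rho .
\end{equation}
\end{definition}

The sum in \eqref{eq:energy} is the expected number of constraints violated by $\sqrt\rho\,\theta$. Our answer to Problem~\ref{problem:correction} is that $\cE$ controls both the loss of norm and the length of the correction.

\begin{theorem}[Feasibility correction without RIP]\label{thm:correction}
Let $d\ge2$, and let $a_1,\ldots,a_n\in\Sph^d$ and $b_1,\ldots,b_n>0$ be arbitrary. For every $\lambda\in[0,1]$ and every convex function $g:\R\to\R$,
\begin{equation}\label{eq:correction}
    \E\min_{x\in K,\ |x|\le1}
    \Bigl[\lambda(1-|x|^2)+(1-\lambda)|x-\theta|^2+\sum_{i=1}^ng(a_i^\top x)\Bigr]
    \le\cE+n\,\E g(\theta_1).
\end{equation}
\end{theorem}

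\begin{remark}[Size of the energy]
Since $S$ is nonincreasing, $\cE$ is at most $e/(d-1)$ times the expected number of constraints violated by $\theta$. For small caps it is much smaller, as the integral concentrates near $\rho=1$. The function $g$ lets us bound the number of constraints that are nearly tight after the correction.
\end{remark}

\paragraph{Coverings by caps.}
The main application of Theorem~\ref{thm:correction} solves Problem~\ref{problem:density}.

\begin{theorem}[Linear lower bound]\label{thm:density}
Let $d\ge2$ and $0<\varphi<\pi/2$. Every covering of $\Sph^d$ by caps of radius $\varphi$ has density
\[
    \delta\ge\frac{d}{e^2}.
\]
\end{theorem}

The $2d+2$ caps centered at the vertices of the cross-polytope, with $\cos\varphi=(d+1)^{-1/2}$, form a covering of density $(0.317\ldots+o(1))d$. Thus no bound valid for all radii can improve Theorem~\ref{thm:density} asymptotically by a factor of $2.35$.

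A second application measures the uncovered set. If $p\to0$, $\delta\to\infty$, and $\delta=o(d)$, then
\[
    \sigma\Bigl(\Sph^d\setminus\bigcup_iC_i\Bigr)\ge e^{-(1+o(1))\delta}
\]
for every choice of centers; see Theorem~\ref{thm:uncovered}. Independent random centers leave $(1-p)^n\le e^{-\delta}$ uncovered on average. On the exponential scale, they are therefore optimal throughout the sublinear range of densities.

\paragraph{Related work.}
Coxeter, Few, and Rogers \cite{CFR} proved that coverings of $\R^d$ by equal balls have density at least $(e^{-3/2}+o(1))d$. Their method gives a linear bound on the sphere for radii of order at most $d^{-1/2}$ \cite[Lemma~6.8.4]{Bor}. At the other extreme, any covering uses at least $d+2$ caps, which gives a linear bound when $p$ is bounded below. The closest earlier result between these extremes is due to Jones and McPartlon \cite{JM}. Using multiplicative weights, they showed that
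\[
    \delta\ge\frac{cd}{\sqrt{\log(1+n/d)}}
    \qquad\text{if }p\ge2^{-o(\sqrt d)}.
\]
Theorem~\ref{thm:density} removes both the denominator and the restriction on $p$. It includes fixed radii such as $\varphi=\pi/3$, for which \cite{JM} reports only the volume bound. In the opposite direction, B\"or\"oczky and Wintsche \cite{BW} constructed coverings with
\begin{equation}\label{eq:BW}
    \delta\le Cd\log(1+d\cos^2\varphi)
    \qquad\text{whenever }\cos\varphi\ge(d+1)^{-1/2};
\end{equation}
see also \cite{Dum}. The recent lower bound of order $d\log d$ in \cite{OAI} concerns translates of a specially constructed convex body and does not apply to caps.

Our strategy comes from \cite{AVZ}. That paper starts from an almost feasible point, uses increments orthogonal to the gradient of the objective, treats the active constraints by a joint projection, and controls their number through a violation energy. There, the RIP limits the effect of a correction on the other constraints. Here, the correction is spread along a random walk, and a projection can only reduce the variance seen by another constraint.

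Walks that stick to the faces of a polytope were used by Lovett and Meka \cite{LM}. The algorithm in \cite{JM} descends from theirs and also takes steps orthogonal to the current point. Klartag \cite{Kla} used a sticky walk to gain a factor equal to the number of degrees of freedom in lattice packing. The hinge functions in our proof are the classical tool for bounding the maximum of a martingale; see \cite{DG}. Our addition is a convex barrier built from the spherical heat semigroup. Exponential weights lose an unbounded factor against the measure of a cap, whereas this barrier loses only a factor $e$, for every radius.

Partial coverings of bounded density were studied by Erd\H{o}s, Few, and Rogers \cite{EFR} and by Hoehner and Kur \cite{HK}. Our concern in Theorem~\ref{thm:uncovered} is density as large as a constant multiple of $d$. Its proof also uses a one-sided substitute for \v{S}id\'ak's inequality \cite{Sid}, Lemma~\ref{lem:gaussian}. We prove this lemma but claim no novelty for it. Replacing symmetry by a condition on the barycenter is an idea from \cite{SW,NT}, and centering by an exponential tilt is used in \cite{Mul}.

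\paragraph{Organization.}
We prove Theorem~\ref{thm:correction} in Section~\ref{sec:correction} and derive the covering results in Section~\ref{sec:applications}. Section~\ref{sec:discussion} describes what remains open. Appendix~\ref{sec:tools} contains the estimates for cap measures and the Gaussian lemma.

\paragraph{Notation.}
The Euclidean norm is $|\cdot|$, and $u_+=\max\{u,0\}$. The point $\theta$ is always uniform on $\Sph^d$. We write $\Phi$ for the standard Gaussian distribution function and $\bar\Phi=1-\Phi$. For $b\in(0,1)$, set
\[
    \ell(b)=-\frac{S'(b)}{S(b)},\qquad \kappa(b)=b\,\ell(b).
\]

\section{Correction along a random walk}\label{sec:correction}

Let a free point $y$ travel outward from a small sphere to the unit sphere, staying uniformly distributed on each intermediate sphere. A feasible point $x$ follows it as closely as the constraints allow. Algorithm~\ref{alg:step} describes one move of this pair.

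\begin{algorithm}[ht]
\caption{One correction step}\label{alg:step}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $y\ne0$, a point $x\in K$ with $|x|\le|y|$, and a step size $s>0$.
\STATE $I\gets\{i:a_i^\top x=b_i\}$.
\STATE $\Pi\gets$ the orthogonal projection onto $\bigl(\{x\}\cup\{a_i:i\in I\}\bigr)^\perp$.
\STATE Draw $\xi$ uniformly from the unit sphere of $y^\perp$.
\STATE \textbf{return} $y_s=y+s\xi$ and $x_s=x+s\Pi\xi$.
\end{algorithmic}
\end{algorithm}

\paragraph{Design principles.}
\begin{enumerate}
\item \textbf{Control of the objective:} The increment is orthogonal to $x$. Each active constraint takes away at most a fraction $1/d$ of the growth of $|x|^2$.
\item \textbf{No interference:} Active constraints stay satisfied. No constraint sees more variance than it would for a free point at the same height.
\item \textbf{Separate accounting:} The cost of activating a constraint is paid by a barrier that depends on that constraint alone.
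\end{enumerate}

\begin{lemma}[First and second principles]\label{lem:step}
In Algorithm~\ref{alg:step}, put $\rho=|y|^2$ and $q=1-\E|\Pi\xi|^2$. Then $|x_s|^2\le|y_s|^2=\rho+s^2$, and $x_s\in K$ for all $\xi$ once $s$ is sufficiently small. Moreover:
\begin{enumerate}[label=(\alph*)]
\item Each of $|y|^2-|x|^2$ and $|x-y|^2$ increases in expectation by $s^2q$, and
\[
    q\le\frac1d\Bigl(|I|+\frac{|x-y|^2}{\rho}\Bigr).
\]
\item For every $a\in\Sph^d$, the variable $a^\top\Pi\xi$ is centered, and
\[
    \E(a^\top\Pi\xi)^2\le\frac1d\Bigl(1-\frac{(a^\top x)^2}{\rho}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Orthogonality gives $|y_s|^2=\rho+s^2$ and $|x_s|^2=|x|^2+s^2|\Pi\xi|^2$. The values of the active constraints do not change, and the remaining constraints have positive slack. This proves the first assertions.

Since $\E\xi=0$ and $|\xi-\Pi\xi|^2=1-|\Pi\xi|^2$, both expected increments in (a) equal $s^2q$. The covariance of $\xi$ is $1/d$ times the projection onto $y^\perp$, so
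\[
    \E|\Pi\xi|^2=\frac1d\Bigl(\operatorname{rank}\Pi-\frac{|\Pi y|^2}{\rho}\Bigr).
\]
Now use $\operatorname{rank}\Pi\ge d-|I|$ and $\Pi y=\Pi(y-x)$.

The second moment in (b) is at most $|\Pi a|^2/d$. This suffices if $x=0$. Otherwise, $\Pi x=0$ and $|x|^2\le\rho$ give $|\Pi a|^2\le1-(a^\top x)^2/|x|^2\le1-(a^\top x)^2/\rho$.
\end{proof}

\begin{proposition}[Third principle]\label{prop:barrier}
Let $b,\varepsilon>0$, and let $g:\R\to\R$ be convex. There is a polynomial $\psi(\rho,h)$ in $h$, with coefficients continuously differentiable in $\rho\in(0,1]$, such that the following hold for $0<\rho\le1$ and $h^2\le\rho$.
\begin{enumerate}[label=(\alph*)]
\item \textbf{Convexity:} $\partial_h^2\psi\ge0$.
\item \textbf{Payment for an active constraint:}
\[
    \partial_\rho\psi+\frac1{2d}\Bigl(1-\frac{h^2}\rho\Bigr)\partial_h^2\psi
    \le-\frac{\rho^{-1/d}}{d}\,\mathbf 1_{\{h\ge b\}}.
\]
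\item \textbf{Terminal value:} $\psi(1,\cdot)\ge g$ on $[-1,1]$.
\item \textbf{Mean:}
\[
    \E\psi(\rho,\sqrt\rho\,\theta_1)\le\E g(\theta_1)+\frac ed\int_0^1r^{-1/d}S(b/\sqrt r)\,dr+\varepsilon .
\]
\end{enumerate}
\end{proposition}

We first deduce the correction theorem and then construct the barrier. No limit of random walks is needed: it is enough to apply one step to the best current position of $x$.

\begin{proof}[Proof of Theorem~\ref{thm:correction}]
\textbf{Step 1: The value function.}
Fix $\varepsilon>0$, and let $\psi_i$ be the barrier for $b_i$ and $g$. Set $w(\rho)=\rho^{-1/d}$. For $0<|y|\le1$ and $\rho=|y|^2$, define
\[
    \Psi(x,y)=\lambda(\rho-|x|^2)+(w(\rho)-\lambda)|x-y|^2+\sum_{i=1}^n\psi_i(\rho,a_i^\top x),
\]
\[
    U(y)=\min_{x\in K,\ |x|\le|y|}\Psi(x,y),
    \qquad u(\rho)=\E U(\sqrt\rho\,\theta).
\]
Because $K$ is closed, convex, and contains the origin, the compact set in the minimum varies continuously with $y$. Hence $U$ and $u$ are continuous. We will show that $u$ is nonincreasing.

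\smallskip
\noindent\textbf{Step 2: One step from a minimizer.}
Fix $y$ with $0<\rho<1$, choose a minimizer $x$, and apply Algorithm~\ref{alg:step}. For small $s$, the point $x_s$ is admissible for $U(y_s)$. Taylor's formula, Lemma~\ref{lem:step}, and parts (a) and (b) of Proposition~\ref{prop:barrier} give
\[
\begin{aligned}
    \limsup_{s\downarrow0}\frac{\E_\xi U(y_s)-U(y)}{s^2}
    &\le w'(\rho)|x-y|^2+w(\rho)q
      +\sum_i\Bigl[\partial_\rho\psi_i+\tfrac12\,\partial_h^2\psi_i\;\E(a_i^\top\Pi\xi)^2\Bigr]\\
    &\le w'(\rho)|x-y|^2+\frac{w(\rho)}d\Bigl(|I|+\frac{|x-y|^2}\rho\Bigr)-\frac{w(\rho)}d|I|.
\end{aligned}
\]
The last expression is zero, since $w'(\rho)=-w(\rho)/(d\cdot\rho)$.

\smallskip
\noindent\textbf{Step 3: Averaging.}
The unmoved point $x$ is also admissible for $U(y_s)$. Using it, and $\E\xi=0$, we get $\E_\xi U(y_s)-U(y)\le Cs^2$ whenever $\rho+s^2\le1$. Here $C$ is uniform over the sphere $|y|^2=\rho$. We may therefore average Step~2 over this sphere by the reverse Fatou lemma. If $y$ is uniform on it, rotation invariance makes $y_s$ uniform on the sphere of radius $\sqrt{\rho+s^2}$. Thus
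\[
    \limsup_{s\downarrow0}\frac{u(\rho+s^2)-u(\rho)}{s^2}\le0
    \qquad\text{for every }\rho\in(0,1).
\]
A continuous function with this property is nonincreasing.

\smallskip
\noindent\textbf{Step 4: The endpoints.}
Choose $\rho_0\in(0,1)$ with $\sqrt{\rho_0}\le\min_ib_i$. When $|y|^2=\rho_0$, the choice $x=y$ is admissible. Proposition~\ref{prop:barrier}(d) gives
\[
    u(1)\le u(\rho_0)\le\cE+n\,\E g(\theta_1)+n\varepsilon .
\]
By Proposition~\ref{prop:barrier}(c), the left side of \eqref{eq:correction} is at most $u(1)$. Let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
\textbf{Step 1: Heat flow preserves convexity.}
On functions of the first coordinate $z\in[-1,1]$, the Laplace--Beltrami operator of $\Sph^d$ is
\[
    L_df=(1-z^2)f''-d\,zf'.
\]
It preserves the space of polynomials of degree at most $N$. On this space, the matrix exponential $e^{tL_d}$, $t\ge0$, agrees with the heat semigroup of $\Sph^d$. It therefore preserves the mean $\E f(\theta_1)$ and nonnegativity on $[-1,1]$. Differentiating twice gives $(L_df)''=L_{d+4}f''-(2d+2)f''$, and hence
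\[
    (e^{tL_d}f)''=e^{-(2d+2)t}e^{tL_{d+4}}f''.
\]
Consequently, $e^{tL_d}$ also preserves convexity on $[-1,1]$.

\smallskip
\noindent\textbf{Step 2: A convex majorant of a cap.}
Fix $\eta\in(0,1)$. For $r\in(0,1]$, put
\[
    z_r=\min\{b/\sqrt r,\,1-\eta\},
    \qquad f_r(z)=\bigl(1+\ell(z_r)(z-z_r)\bigr)_+ .
\]
This function is convex and nonnegative, and it is at least $1$ for $z\ge b/\sqrt r$. With $\ell=\ell(z_r)$, Lemma~\ref{lem:caps}(i) gives
\begin{equation}\label{eq:hinge}
    \E f_r(\theta_1)=\ell\int_{z_r-1/\ell}^\infty S(z)\,dz
    \le eS(z_r)\le eS(b/\sqrt r)+eS(1-\eta).
\end{equation}
Let $\tilde f_r$ and $\tilde g$ be the Bernstein polynomials of degree $N$ of $f_r$ and $g$ on $[-1,1]$. The Bernstein polynomial of a convex function is convex and lies above that function. The functions $f_r$ depend continuously on $r$ and have a common Lipschitz constant. Hence $\tilde f_r$ is continuous in $r$, and $\tilde f_r\to f_r$ uniformly in $r$ and $z$ as $N\to\infty$. Likewise $\tilde g\to g$ uniformly.

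\smallskip
\noindent\textbf{Step 3: The barrier.}
Write $t(\rho,r)=\log(r/\rho)/(2d)$, and define
\[
    F(\rho,\cdot)=e^{t(\rho,1)L_d}\tilde g+\frac1d\int_\rho^1r^{-1/d}e^{t(\rho,r)L_d}\tilde f_r\,dr,
    \qquad\psi(\rho,h)=F(\rho,h/\sqrt\rho).
\]
This function has the required regularity. Step~1 gives (a), and $\psi(1,\cdot)=\tilde g$ gives (c). With $z=h/\sqrt\rho$, the chain rule yields
\[
    \partial_\rho\psi+\frac{1-z^2}{2d}\,\partial_h^2\psi
    =\partial_\rho F+\frac{L_dF}{2\rho\,d}
    =-\frac{\rho^{-1/d}}d\,\tilde f_\rho(z),
\]
which proves (b). Finally, the semigroup preserves means. Thus (d) follows from \eqref{eq:hinge} by taking $\eta$ small and then $N$ large.
\end{proof}

\section{Applications}\label{sec:applications}

We return to the equal caps \eqref{eq:caps}. In this section, $b=\cos\varphi$, $p=S(b)$, $\ell=\ell(b)$, and $\kappa=\kappa(b)$.

\subsection{Coverings by caps: the linear lower bound}

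We tighten the constraints so that the expected number of violations grows by at most a factor $e$. If the density is small, this tightening more than compensates for the norm lost in the correction.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
\textbf{Step 1: Tightening.}
Set $m=\kappa/2$ and $R=1+1/m$, and take all $b_i=b/\sqrt R$ in \eqref{eq:K}. Since the caps cover the sphere, each $x\ne0$ satisfies $a_i^\top x\ge b|x|$ for some $i$. Therefore $|x|^2\le1/R$ on $K$. Theorem~\ref{thm:correction}, with $\lambda=1$ and $g=0$, gives
\begin{equation}\label{eq:energy_lower}
    \cE\ge1-\frac1R=\frac1{m+1}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: The violation energy.}
Lemma~\ref{lem:caps}(i) gives $S(b/\sqrt{R\rho})\le p(R\rho)^m$. Since $d\ge2$,
\begin{equation}\label{eq:energy_upper}
    \cE\le\frac{e\delta}d\cdot\frac{R^m}{m+1-1/d}\le\frac{e\delta}d\cdot\frac{R^m}{m+1/2}.
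\end{equation}
With $u=1/(m+1)$, we have
\[
    m\log R=1-\sum_{k\ge1}\frac{u^k}{k(k+1)}
    \le1-\sum_{k\ge1}\frac{u^k}{k2^k}=1+\log(1-u/2).
\]
Thus $R^m\le e(m+1/2)/(m+1)$, and \eqref{eq:energy_upper} becomes $\cE\le e^2\delta/(d(m+1))$. Comparison with \eqref{eq:energy_lower} proves the theorem.
\end{proof}

\begin{remark}[Unequal caps]
Suppose that caps of radii $\varphi_i<\pi/2$ cover $\Sph^d$ and that $\tan\varphi_i\le M\tan\varphi_j$ for all $i,j$. Then their total measure is at least $d/(e^2M^2)$. Indeed, set $m_i=\kappa(\cos\varphi_i)/2$ and $m=\max_im_i$. Lemma~\ref{lem:caps}(ii) gives $m_i\ge m/M^2$. The proof above, with $b_i=\cos\varphi_i/\sqrt R$, then loses only a factor $M^2$ in \eqref{eq:energy_upper}.
\end{remark}

We record three consequences. The first bounds the minimal spherical dispersion \cite{LSS}, or equivalently the worst-case spherical discrepancy \cite{JM}, for all $n$ and $d$.

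\begin{corollary}\label{cor:consequences}
Let $d\ge2$.
\begin{enumerate}[label=(\roman*)]
\item Any $n$ points of $\Sph^d$ miss some open cap of measure $\min\{1/2,\,d/(e^2n)\}$.
\item For $0<\varphi<\pi/2$, every covering of $\Sph^d$ by caps of radius $\varphi$ has at least
\[
    \frac{d^{3/2}\cos\varphi}{3\sin^d\varphi}
\]
members. So does every inclusion-maximal subset of $\Sph^d$ with pairwise angles at least $\varphi$.
\item Covering a ball of radius $r>1$ in $\R^{d+1}$ requires at least $\frac13d^{3/2}r^d\sqrt{1-r^{-2}}$ unit balls.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), let $p<\min\{1/2,d/(e^2n)\}$. The caps of measure $p$ around the given points miss some $x$, so the cap of measure $p$ around $x$ is empty. Let $p$ increase and use compactness.

For (ii), combine Theorem~\ref{thm:density} with Lemma~\ref{lem:caps}(iii) and $\sqrt{2\pi}/e^2>1/3$. The caps of radius $\varphi$ around a maximal separated set form a covering.

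For (iii), a unit ball meets the boundary sphere within a cap of angular radius $\arcsin(1/r)$. Apply (ii).
\end{proof}

\subsection{The measure of the uncovered set}

Theorem~\ref{thm:density} used only the norm of the corrected point. We now use its distance from $\theta$ and the function $g$ as well.

\begin{theorem}[Uncovered measure up to linear density]\label{thm:uncovered}
For every $\varepsilon\in(0,1)$ there is $c=c(\varepsilon)>0$ with the following property. If $d\ge2$, $p\le c$, and $\delta=np\le cd$, then any $n$ caps of measure $p$ satisfy
\[
    \sigma\Bigl(\Sph^d\setminus\bigcup_{i=1}^nC_i\Bigr)\ge(1-\varepsilon)e^{-(1+\varepsilon)\delta}.
\]
\end{theorem}

We take a small Gaussian step in the tangent plane at $\theta$. In that plane the constraints define a convex polyhedron, whose Gaussian measure can be bounded from below once we know a point well inside it. The correction theorem supplies such a point.

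\begin{proof}
It suffices to prove the lower bound $(1-\varepsilon)^2e^{-(1+3\varepsilon)\delta}$ for $\varepsilon\le1/3$. If $\delta\le\varepsilon$, the union bound does this. Assume that $\delta>\varepsilon$. We choose a large $T\ge1$ depending on $\varepsilon$, then a small $\eta\in(0,1/20)$, and finally $c$. We have $d\ge\varepsilon/c$ and, by Lemma~\ref{lem:caps}(i), $\kappa\ge\log(1/(2c))$. Thus $d$ and $\kappa$ may be assumed arbitrarily large in terms of $\varepsilon,T,\eta$. Set
\[
    \tau=\frac{T}{\kappa d},\qquad v(h)=\ell(b-h).
\]

\smallskip
\noindent\textbf{Step 1: A convex penalty.}
For $v\ge-T/4$, define
\[
    t_0(v)=\frac{(1/2-2\eta)T+v}{(1+2\eta)\sqrt T},
    \qquad G(v)=(1+\varepsilon)\bar\Phi(t_0(v))+\eta e^{-2v}.
\]
On this range $t_0(v)\ge\sqrt T/8$, so $G$ is positive, decreasing, and convex. Extend it to $v<-T/4$ by its tangent line. The identity $\int_\R\bar\Phi((\mu+v)/r)e^v\,dv=e^{r^2/2-\mu}$, valid for $r>0$, gives
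\[
    \int_\R G(v)e^v\,dv
    \le(1+\varepsilon)e^{(4\eta+2\eta^2)T}+\eta e^{T/4}+e^{-T/4}\bigl(2+3\eta e^{T/2}\bigr).
\]
The last term accounts for the linear extension. For large $T$ and then small $\eta$, the right side is at most $1+2\varepsilon$. Lemma~\ref{lem:caps}(i) gives $\Prob\{v(\theta_1)<r\}\le pe^r$ for every $r$. Integration by parts now yields
\begin{equation}\label{eq:penalty}
    \E G(v(\theta_1))\le(1+2\varepsilon)p.
\end{equation}

\smallskip
\noindent\textbf{Step 2: Correcting the deep violations.}
Take all $b_i=b+T/(4\ell)$ in \eqref{eq:K}. For $\rho\le1$, Lemma~\ref{lem:caps}(i) gives $S(b_i/\sqrt\rho)\le pe^{-T/4}\rho^{\kappa/2}$. Hence, for large $T$,
\[
    \frac{2\cE}{\tau}\le\frac{4e^{1-T/4}}T\,\delta\le\varepsilon\delta .
\]
For $\lambda=1/2$, the first two terms in \eqref{eq:correction} add up to $1-x^\top\theta$. Define the continuous nonnegative function
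\[
    \Gamma(\theta)=\min_{x\in K,\ |x|\le1}\Bigl[\frac{2(1-x^\top\theta)}\tau+\sum_iG(v(a_i^\top x))\Bigr].
\]
Theorem~\ref{thm:correction} with $g=(\tau/2)\,G\circ v$, together with \eqref{eq:penalty}, gives
\begin{equation}\label{eq:Gamma}
    \E\Gamma\le(1+3\varepsilon)\delta\le2\delta .
\end{equation}
Call $\theta$ \emph{good} if $\Gamma(\theta)\le2\delta/\varepsilon$. This event has probability at least $1-\varepsilon$. On it, $\Gamma/d\le2c/\varepsilon$ is as small as we wish.

\smallskip
\noindent\textbf{Step 3: An interior point in the tangent plane.}
Fix a good $\theta$ and a minimizer $x$. Put
\[
    D=1-x^\top\theta,\qquad h_i=a_i^\top x,\qquad v_i=v(h_i)\ge-T/4 .
\]
Since $2D\le\tau\Gamma$, the quantity $\kappa D\le T\Gamma/(2d)$ is small. In particular $D\le1/4$. The point $x'=x/(1-D)$ lies in $\theta+\theta^\perp$, and
\begin{equation}\label{eq:shift}
    |x'-\theta|^2=|x'|^2-1\le(1-D)^{-2}-1\le4D .
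\end{equation}
Let $b'=b+(1/2-\eta)T/\ell$. Using $\ell h_i\le\kappa+T/4$, we obtain, for small $c$,
\begin{equation}\label{eq:slack}
    \ell(b'-a_i^\top x')=(1/2-\eta)T+v_i-\frac{\ell h_iD}{1-D}\ge(1/2-2\eta)T+v_i>0.
\end{equation}

Let $\nu_i$ be the length of the projection of $a_i$ onto $\theta^\perp$. The sine of the angle between two lines satisfies the triangle inequality. Passing through the line spanned by $x$ and using $|x|\le1$, we get
\[
    \nu_i\le\sqrt{1-h_i^2}+\sqrt{2D}.
\]
Since $1-h_i^2\le1-b^2+2b(b-h_i)$, Lemma~\ref{lem:caps}(ii) gives
\[
    \ell^2\tau(1-h_i^2)\le T\Bigl(1+\frac1\kappa+\frac{2v_i}d\Bigr).
\]
We also have $db^2\ge1$. This is clear if $b^2\ge1/2$; otherwise the same lemma gives $db^2\ge\kappa/4\ge1$. Therefore
\[
    2D\,\ell^2\tau\le\ell^2\tau^2\Gamma=\frac{T^2\Gamma}{b^2d^2}\le\frac{T^2\Gamma}d .
\]
For small $c$, these estimates imply
\begin{equation}\label{eq:noise}
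    \ell\sqrt\tau\,\nu_i\le(1+\eta)\sqrt{T\bigl(1+2(v_i)_+/d\bigr)}.
\end{equation}

\smallskip
\noindent\textbf{Step 4: The Gaussian step.}
Let $Z$ be a standard Gaussian vector in $\theta^\perp$, and set $W=\theta+\sqrt\tau Z$. If $\nu_i=0$, the inequality $a_i^\top W\le b'$ always holds by \eqref{eq:slack}. Otherwise it confines $Z$ to a halfspace containing $z_0=(x'-\theta)/\sqrt\tau$. The boundary of this halfspace is at distance
\[
    t_i=\frac{b'-a_i^\top x'}{\sqrt\tau\,\nu_i}
\]
from $z_0$. If $v_i\le\eta d/2$, then \eqref{eq:slack} and \eqref{eq:noise} give $t_i\ge t_0(v_i)$. If $v_i>\eta d/2$, they give $t_i^2\ge\eta d\,v_i/(16T)$. For large $d$, the latter bound implies $2\bar\Phi(t_i)\le e^{-3v_i}\le\eta e^{-2v_i}$. In both cases,
\[
    t_i\ge\sqrt T/8
    \qquad\text{and}\qquad
    (1+\varepsilon)\bar\Phi(t_i)\le G(v_i).
\]
For large $T$, Lemma~\ref{lem:gaussian} and \eqref{eq:shift} now give
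\begin{equation}\label{eq:conditional}
    \Prob\{a_i^\top W\le b'\text{ for all }i\mid\theta\}
    \ge\exp\Bigl(-\frac{2D}\tau-\sum_iG(v_i)\Bigr)=e^{-\Gamma(\theta)}.
\end{equation}

\smallskip
\noindent\textbf{Step 5: Returning to the sphere.}
The lower tail bound for the chi-squared distribution gives
\[
    \Prob\{|Z|^2<(1-\eta)d\}\le e^{-\eta^2d/4}\le\varepsilon e^{-\Gamma(\theta)},
\]
because $\Gamma/d$ is small and $d$ is large. Outside this event, for large $\kappa$,
\[
    |W|^2\ge1+\frac{(1-\eta)T}\kappa>\Bigl(1+\frac{(1/2-\eta)T}\kappa\Bigr)^2=\Bigl(\frac{b'}b\Bigr)^2.
\]
If the event in \eqref{eq:conditional} also occurs, then $W/|W|$ lies in none of the caps. Given a good $\theta$, this happens with probability at least $(1-\varepsilon)e^{-\Gamma(\theta)}$.

Define $W$ in the same way for every $\theta$. By rotation invariance, $W/|W|$ is uniform on $\Sph^d$. Conditioning on $\theta$ being good cannot increase the mean of $\Gamma$. Jensen's inequality therefore gives
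\[
    \sigma\Bigl(\Sph^d\setminus\bigcup_iC_i\Bigr)
    \ge(1-\varepsilon)\,\E\bigl[e^{-\Gamma}\mathbf 1_{\{\theta\text{ good}\}}\bigr]
    \ge(1-\varepsilon)^2e^{-\E\Gamma}.
\]
The claim follows from \eqref{eq:Gamma}.
\end{proof}

\section{Discussion and further questions}\label{sec:discussion}

\paragraph{The exact simplex bound.}
Place caps of radius $\varphi$ at the vertices of a regular spherical simplex of circumradius $\varphi$. Let $\tau_d(\varphi)$ be the average number of these caps containing a point of the simplex. The simplex bound conjecture asserts that every covering has density at least $\tau_d(\varphi)$. Since $\tau_d(\varphi)\le d+1$, Theorem~\ref{thm:density} proves it up to the factor $e^2(1+1/d)$, for every radius. We do not obtain the exact constant. In the Euclidean limit, our constant $e^{-2}$ is smaller than the constant $e^{-3/2}$ of \cite{CFR}.

\paragraph{The remaining logarithm.}
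Theorem~\ref{thm:density} and \eqref{eq:BW} show that the optimal density has order $d$ when $(d+1)\cos^2\varphi$ lies between $1$ and a fixed constant. For a fixed radius, they place it between $d/e^2$ and $Cd\log d$. Our argument spends one dimension on each active constraint, so it cannot give a superlinear bound. Does the estimate in Theorem~\ref{thm:uncovered} persist for $\delta\le Md$, for every fixed $M$, when $p$ is small enough and $d$ is large? For fixed $p$ it cannot hold beyond a linear range, by \eqref{eq:BW}.

\paragraph{Finding an uncovered point.}
The bound of \cite{JM} comes with a polynomial-time algorithm. Our proof uses infinitesimal steps and gives no running time. Does a discretization of Algorithm~\ref{alg:step} find an uncovered point in polynomial time whenever $\delta\le cd$?

\appendix

\section{Technical tools}\label{sec:tools}

\begin{lemma}[Measures of caps]\label{lem:caps}
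Let $d\ge2$ and $b\in(0,1)$, and write $\ell=\ell(b)$ and $\kappa=\kappa(b)$.
\begin{enumerate}[label=(\roman*)]
\item For every $z\in\R$, we have $S(z)\le S(b)e^{-\ell(z-b)}$. In particular, $S(ub)\le S(b)u^{-\kappa}$ for $u>0$, and $\kappa\ge\log(1/(2S(b)))$.
\item We have
\[
    1\le\frac{\kappa(1-b^2)}{d\,b^2}\le1+\frac1\kappa .
\]
The middle expression is nonincreasing in $b$, and $\kappa$ is increasing in $b$.
\item We have $S(b)\le(1-b^2)^{d/2}/(b\sqrt{2\pi d})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density of $\theta_1$ is $c_d(1-z^2)^{(d-2)/2}$ on $[-1,1]$, where $c_d\le\sqrt{d/(2\pi)}$. It is log-concave, so $S$ is log-concave \cite{Pre}. The tangent line to $\log S$ at $b$ gives the first claim in (i). The other two follow from $u-1\ge\log u$ and $S(0)=1/2$.

Direct integration gives
\[
    \E[\theta_1\mid\theta_1>b]=\frac{c_d(1-b^2)^{d/2}}{d\,S(b)}=\frac{\ell(1-b^2)}d .
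\]
The left side equals $b+\int_0^\infty S(b+r)/S(b)\,dr$. By (i), it lies between $b$ and $b+1/\ell$. This proves the inequalities in (ii) and (iii). By log-concavity, the last integral is nonincreasing in $b$ and $\ell(b)$ is nondecreasing. The monotonicity claims follow.
\end{proof}

\begin{lemma}[Gaussian measure of a polyhedron]\label{lem:gaussian}
For every $\varepsilon>0$ there is $t_*\ge1$ such that the following holds. Let $\gamma$ be the standard Gaussian measure on $\R^d$, let $z_0\in\R^d$, let $u_1,\ldots,u_n$ be unit vectors, and let $t_1,\ldots,t_n\ge t_*$. Then
\[
    \gamma\{z:u_i^\top(z-z_0)\le t_i\text{ for all }i\}
    \ge\exp\Bigl(-\frac{|z_0|^2}2-(1+\varepsilon)\sum_{i=1}^n\bar\Phi(t_i)\Bigr).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Centering.}
For a closed convex set $Q$ containing the unit ball, define
\[
    J(Q)=\min_{y\in\R^d}\log\int_Qe^{y^\top z}\,d\gamma(z).
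\]
The integral is at most $1$ at $y=0$ and tends to infinity with $|y|$, uniformly in $Q$. Thus the minimizers lie in a fixed compact set. At a minimizer, the probability measure proportional to $e^{y^\top z}\mathbf 1_Q\,d\gamma$ has mean zero. We have $J(\R^d)=0$ and
\[
    \gamma(z_0+Q)=e^{-|z_0|^2/2}\int_Qe^{-z_0^\top z}\,d\gamma(z)\ge e^{-|z_0|^2/2+J(Q)}.
\]
Fix a unit vector $u$, and put $Q_s=Q\cap\{u^\top z\le s\}$ and $j(s)=J(Q_s)$ for $s\ge1$. The function $j$ is continuous and tends to $J(Q)$ as $s\to\infty$. It suffices to bound its upper right derivative by $(1+\varepsilon)\Phi'(s)$ for $s\ge t_*$. Indeed, this gives $j(t)\ge J(Q)-(1+\varepsilon)\bar\Phi(t)$, and we can add the constraints one at a time.

\smallskip
\noindent\textbf{Step 2: The density at the boundary.}
Fix $s$ and a minimizer $y$ for $Q_s$. Let $f$ be the density of $s-u^\top z$ under the corresponding centered measure. It is supported on $[0,\infty)$ and has mean $s$. Keeping $y$ fixed while increasing $s$ shows that the upper right derivative of $j$ is at most $f(0+)$. Here we use that the marginal of $e^{y^\top z}\mathbf 1_Q\,d\gamma$ in direction $u$ is log-concave and positive near zero, so it has no upward jump at $s$.

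Put $a=s-s^{-2}$ and $f_0(r)=\Phi'(r-a)/\Phi(a)$ for $r\ge0$. For large $s$, this probability density satisfies
\[
    \int_0^\infty rf_0(r)\,dr=a+\frac{\Phi'(a)}{\Phi(a)}\le s,
    \qquad f_0(0)\le(1+\varepsilon)\Phi'(s).
\]
Marginals of log-concave functions are log-concave \cite{Pre}. Factoring out the Gaussian density in direction $u$, we see that $f/f_0$ is log-concave. Suppose that $f(0+)>f_0(0)$. Then there is a finite $r_0>0$ such that $f>f_0$ on $(0,r_0)$ and $f\le f_0$ on $(r_0,\infty)$. It follows that $\int(r-r_0)(f-f_0)\,dr<0$, so the mean of $f$ is less than $s$. This contradiction proves that $f(0+)\le(1+\varepsilon)\Phi'(s)$.
\end{proof}

\end{document}
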